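\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\cut}{\operatorname{cut}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}
\title[A Linear Time Multigrid Method for Graph Laplacians]{A Linear Time Multigrid Method for Graph Laplacians and Electrical Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A graph Laplacian system is the multiplier equation of a constrained minimization problem for the flux. A randomized multigrid method is constructed which solves it to relative accuracy $\epsilon$ in $O(m\log(1/\epsilon))$ expected operations, set-up included, on a connected weighted graph with $m$ edges. This removes the factor $(\log\log n)^{O(1)}$ from the bound of Jambulapati and Sidford and is optimal for fixed $\epsilon$. The proof rests on a stable multilevel decomposition of fluxes, which certifies bounded effective resistances in linear time. These certificates allow the coarse operators to be applied by sampling, without ever being assembled.
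\end{abstract}

\maketitle

\section{Introduction}
Given a connected graph with $n$ vertices, $m$ edges and conductances $w_e>0$, and a source $b\in\mathbb R^n$ with zero sum, we consider the problem
\begin{equation}\label{flow}
\min_{Bf=b}\ \sum_e f_e^2/w_e ,
\end{equation}
where $B$ is the vertex-edge incidence matrix. The minimizer is the electrical flow $f^*=WB^Tx^*$, where $W=\operatorname{diag}(w_e)$ and the Lagrange multiplier $x^*$ solves the Laplacian system
$$
Lx^*=b,\qquad L=BWB^T .
$$
A long-standing question is whether this system can be solved on every graph with the complexity that multigrid attains for the Poisson equation. We shall show that it can.

\begin{theorem}\label{th:main}
There is a randomized algorithm which, after a set-up of expected cost $O(m)$, computes for any such $b$ and any $\epsilon\in(0,1/2)$, in $O(m\log(1/\epsilon))$ expected operations, a vector $x$ with
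$$
\E\|x-x^*\|_L^2\le \epsilon^2\|x^*\|_L^2 .
$$
The constants depend neither on the graph nor on the conductances.
\end{theorem}

The flux $WB^Tx$ then approximates $f^*$ with the same relative error in the energy norm of \eqref{flow}. We count operations on a random access machine with words of $O(\log m)$ bits, random words and exact real arithmetic, on which the binary exponent of a real number can be read in unit time. We assume $|\log w_e|\le m^{c}$ for a fixed $c$, which permits exponentially large contrast.

Spielman and Teng~\cite{ST} gave the first solver of cost $m(\log n)^{O(1)}\log(1/\epsilon)$. Up to powers of $\log\log n$, the logarithmic factor was reduced to $\log n$ by Koutis, Miller and Peng~\cite{KMP} and to $\sqrt{\log n}$ by Cohen et al.~\cite{CKM}. Simpler methods were found in~\cite{KOSZ,KS}; the first of these is a randomized subspace correction method in $\ker B$. The best bound known to us is $m(\log\log n)^{O(1)}\log(1/\epsilon)$, proved by Jambulapati and Sidford~\cite{JS} for polynomially bounded weights. Linear cost was known for special classes, notably planar graphs~\cite{KM}.

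Our decomposition of fluxes resembles a construction in Chen's work on multigrid methods for constrained minimization~\cite{Chen}. There the estimates are made on the side of the fluxes, and uniform bounds come from a stable multilevel decomposition into local fluxes, with no regularity assumption. A flux with prescribed divergence is built in one V-cycle with post-smoothing only, by prolongating a coarse flux and repairing it locally~\cite[Section 6.1]{Chen}. That paper treats nested finite element meshes. We work on graphs, where the hierarchy has to be found.

Two new ingredients remove the dependence on $n$. The first is a linear time partition of a graph of bounded degree into parts of bounded resistance diameter (Theorem~\ref{th:SD}). Such partitions were shown to exist, with a polynomial time algorithm, by Alev et al.~\cite{AALO}. Here they replace the path sparsifiers of~\cite{JS}, which lose logarithmic factors. The second ingredient concerns sampling. The solvers in~\cite{CKM,JS} invert a sampled graph, which is close to the original one only up to logarithmic factors, so the inner accuracy has to depend on $n$. We never invert such an approximation of a coarse operator. The coarse operators keep their edges implicitly and satisfy deterministic spectral bounds, and sampling is used in the iteration only to apply them. A variance estimate then suffices.

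Several known tools are used as well: recursive Chebyshev iteration~\cite{AV,ST} with inexact solves~\cite{GO}, the scaling up of a fixed subgraph along the hierarchy~\cite{KMP}, ball growing~\cite{Aw} and the forest construction of~\cite{AKPW}, truncated random walks~\cite{ST2}, recursive spectral cuts~\cite{KVV}, and clustering along a minimum spanning tree as in~\cite{LS}. Sampling the product with a correction, rather than with the iterate, is analogous to variance reduction~\cite{JZ}.

In Section 2 we describe the algorithm for a hierarchy with three properties, and in Section 3 we prove its convergence. Section 4 constructs the stable decomposition of fluxes, and Section 5 uses it to coarsen the implicit edges. In Section 6 we build the hierarchy for an arbitrary weighted graph. Section 7 lists the questions that remain.

\section{Algorithm}
Graphs may have parallel edges, and loops are ignored. A graph and its Laplacian are denoted by the same letter, so the sum of two graphs is their union. We write $|G|$ for the number of edges and
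$$
G(x)=\|x\|_G^2=\sum_{e=uv}w_e(x_u-x_v)^2 .
$$
The notation $G\preceq G'$ means $G(x)\le G'(x)$ for all $x$. The dual norm is the value of a constrained minimization problem:
\begin{equation}\label{dual}
\|b\|_{G,*}=\sup_x\frac{b\cdot x}{\|x\|_G}=\min_{Bf=b}\Big(\sum_ef_e^2/w_e\Big)^{1/2}.
\end{equation}
The effective resistance is $R_G(u,v)=\|\mathbf 1_u-\mathbf 1_v\|_{G,*}^2$. Logarithms are to base $2$.

We fix $\delta=1/100$ and a sufficiently large power of two $K$, which is an absolute constant, and we set $\Lambda=K^{1+\delta}$. Constants hidden in $\lesssim$ are independent of $K$. Those in $O_K(\cdot)$ may depend on it.

A hierarchy consists of connected graphs $A_0=L,A_1,A_2,\dots$, the last of which has a single vertex. For every level $h$ but the last, it also contains a graph $M_h$ on the vertices of $A_h$ and a size $m_h$. Three properties are required.

\smallskip
\noindent{\bf Spectral equivalence (SE)}: $\frac16A_h\preceq M_h\preceq 28K^{1+2\delta}A_h$. Moreover $A_{h+1}$ is a Schur complement of $M_h$, and the corresponding forward elimination and back substitution cost $O_K(m_h)$.

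\smallskip
\noindent{\bf Random evaluation (RE)}: for each fixed $\tau>0$ and any $x$, one can compute at cost $O_K(m_h)$ a random vector $\widetilde A_hx$ with zero sum such that
$$
\E\|\widetilde A_hx-A_hx\|_{A_h,*}^2\le\tau^2\|x\|_{A_h}^2 .
$$

\noindent{\bf Geometric coarsening (GC)}: $\sum_hK^{0.6h}m_h\le 4m$.
\smallskip

The evaluation is exact on level $0$, and every evaluation uses new random numbers. Put
$$
\alpha_0=(28K^{1+2\delta})^{-1},\quad \alpha_1=6,\quad \kappa=\alpha_1/\alpha_0,\quad t_0=\frac{\alpha_1+\alpha_0}{\alpha_1-\alpha_0}.
$$
Let $\mathcal T_i$ be the Chebyshev polynomials and $d$ the least index with $\mathcal T_d(t_0)\ge4$. Then $d\lesssim\sqrt\kappa$, and $\mathcal T_i(t_0)\le16$ for $i\le d$. We take $\eta=c_0/\kappa$ and $\tau=\eta/12$, where $c_0$ is a small absolute constant.

On the last level, ${\rm Solve}_h$ returns zero. On the other levels, $\widetilde M_h^+r$ denotes the result of forward elimination, one call of ${\rm Solve}_{h+1}$, and back substitution.

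\smallskip
\noindent${\rm Cheb}_h(r)$: set $v_0=0$ and $v_1=g=2\widetilde M_h^+r/(\alpha_1-\alpha_0)$. For $1\le i<d$ set
$$
v_{i+1}=2\Big(t_0v_i-\frac{2\,\widetilde M_h^+\widetilde A_hv_i}{\alpha_1-\alpha_0}\Big)-v_{i-1}+2\mathcal T_i(t_0)g .
$$
Return $v_d/\mathcal T_d(t_0)$.

\smallskip
\noindent${\rm Solve}_h(r)$: starting from $x=0$, repeat $x\leftarrow x+{\rm Cheb}_h(r-\widetilde A_hx)$ exactly $\lceil4\log(2/\eta)\rceil$ times. Return $x$.
\smallskip

The algorithm of Theorem~\ref{th:main} is ${\rm Solve}_0(b)$ with $\lceil\log(1/\epsilon)\rceil$ repetitions in place of this number.

\section{Convergence Analysis with Inexact Operators}
A procedure on level $h$ has \emph{accuracy} $\theta$ if, for every $r$ with zero sum, the root mean square of its error in $\|\cdot\|_{A_h}$ is at most $\theta\|r\|_{A_h,*}$. By conditioning, such a bound also applies to random inputs generated before the call.

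\begin{lemma}\label{lm:cheb}
Assume (SE) and (RE). If ${\rm Solve}_{h+1}$ has accuracy $\eta$, then ${\rm Cheb}_h$ has accuracy $1/2$ and ${\rm Solve}_h$ has accuracy $\eta$.
\end{lemma}
\begin{proof}
We drop the index $h$, put $x^*=A^+r$, and let $\|\cdot\|$ denote the root mean square of the $A$-norm. Modulo constant vectors, the operator $\Theta=t_0I-2M^+A/(\alpha_1-\alpha_0)$ is self-adjoint in the $A$-inner product and has spectrum in $[-1,1]$. With exact operators the recursion gives $v_i=(\mathcal T_i(t_0)-\mathcal T_i(\Theta))x^*$. Hence $\|v_i\|\le17\|x^*\|$, and the returned vector has error at most $\|x^*\|/4$.

Block elimination is an $M$-orthogonal decomposition. Thus $\widetilde M^+r'$ has root mean square error at most $\eta\|r'\|_{M,*}$ in the $M$-norm. Since $A\preceq6M$,
$$
\|\widetilde M^+r'-M^+r'\|\le6\eta\|r'\|_{A,*},\qquad \|M^+r'\|\le6\|r'\|_{A,*}.
$$
Together with (RE), this shows that the perturbation made in one step is $\lesssim\eta(\|x^*\|+\varrho)$, where $\varrho$ is the largest deviation in $\|\cdot\|$ of a computed $v_i$ from the exact one. After $l$ further steps a perturbation has been multiplied by $\mathcal U_l(\Theta)$, where $\mathcal U_l$ is the Chebyshev polynomial of the second kind, and this operator has norm at most $l+1$. Therefore $\varrho\lesssim d^2\eta(\|x^*\|+\varrho)$. For small $c_0$ we get $\varrho\le\|x^*\|$. Division by $\mathcal T_d(t_0)\ge4$ proves the first claim.

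Let $e_i$ be the relative error after $i$ repetitions in ${\rm Solve}_h$. The residual is evaluated with relative error at most $\tau(1+e_i)$, so
$$
e_{i+1}\le\tfrac12\big(e_i+\tau(1+e_i)\big)+\tau(1+e_i)\le\tfrac34e_i+\eta/8 .
$$
Thus $e_i\le(3/4)^i+\eta/2$, which proves the second claim.
\end{proof}

\begin{theorem}\label{th:conv}
Given a hierarchy with (SE), (RE) and (GC), the algorithm attains the error bound of Theorem~\ref{th:main} at cost $O_K(m\log(1/\epsilon))$.
\end{theorem}
\begin{proof}
By downward induction, ${\rm Cheb}_0$ has accuracy $1/2$. Residuals on level $0$ are exact, so each repetition halves the root mean square error. Each ${\rm Solve}_h$ calls ${\rm Solve}_{h+1}$ at most $C\sqrt\kappa\log\kappa\le K^{0.6}$ times and does $O_K(m_h)$ other work. By (GC), one call of ${\rm Cheb}_0$ costs $O_K(m)$.
\end{proof}

It remains to construct such a hierarchy in expected linear time.

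\section{Stable Decomposition of Fluxes}
All graphs in this section have unit conductances, and their vertices are called nodes. For a partition $\mathcal P$ of the nodes, $\cut_\Gamma(\mathcal P)$ is the number of edges of $\Gamma$ that join different parts.

\subsection{Coarsening}
\begin{lemma}\label{lm:ball}
Let $\Gamma$ be a graph, possibly with a distinguished node $o$, and let each node $v\ne o$ have a volume $\vol(v)\ge\max\{1,\deg v\}$. Let $k\ge2$, $0<\beta<1$ and $R=\lceil4\beta^{-1}\log k\rceil$. At cost $O(k)$ per node and edge one can find a spanning forest with two kinds of trees:
\begin{itemize}
\item small trees, which have volume less than $k$ and depth at most $R$;
\item large trees, which have depth at most $3R$ and either are rooted at $o$ or have volume at least $k$.
\end{itemize}
The node $o$ and all nodes of volume at least $k$ lie in large trees. At most $\beta|\Gamma|$ edges leave small trees.
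\end{lemma}
\begin{proof}
From each node $v$ run a breadth first search to depth $R$, stopping as soon as it reaches $o$ or collects volume $k$. Call $v$ heavy if it stops for one of these two reasons. Among the search trees of heavy nodes that avoid $o$, choose a maximal disjoint family. Let $U$ be its union together with $o$. Every heavy node is within distance $R$ of $U$.

For some $\rho\in[R,2R)$, at most $|\Gamma|/R$ edges join the nodes at distances $\rho$ and $\rho+1$ from $U$. Extending the chosen trees and $o$ by breadth first search to distance $\rho$ gives the large trees.

In the remaining graph, repeatedly grow a ball until the number of edges leaving it is at most $\beta/4$ times its total degree in $\Gamma$, and remove it. Each unsuccessful step multiplies the total degree by at least $1+\beta/4$. The center is not heavy and $(1+\beta/4)^R\ge k$, so the process stops at radius less than $R$ and volume less than $k$. These balls give the small trees. At most $|\Gamma|/R+\beta|\Gamma|/2\le\beta|\Gamma|$ edges leave them.
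\end{proof}

\begin{lemma}\label{lm:group}
List some vertices of a rooted tree in preorder, repetitions being allowed, and cut the list into consecutive groups. Join each entry to the first entry of its group by the tree path. Then each tree edge is used by the paths of at most two groups.
\end{lemma}
\begin{proof}
The entries below an edge form an interval of the list. A group that uses the edge straddles one of the two ends of this interval.
\end{proof}

\begin{lemma}\label{lm:sample}
Let $\Gamma$ have $n$ nodes and degree at most $\Delta$, and let $1\le D\le\Delta$. At cost $O(n\Delta)$ one can draw a spanning subgraph $\Gamma'$ of degree at most $D$ with the following property. There is a random variable $\xi\geq0$ with $\E\xi\le1+\ln(\Delta+1)$ such that, simultaneously for all partitions $\mathcal P$ into parts connected in $\Gamma$,
$$
\frac{\cut_\Gamma(\mathcal P)}{n\Delta}\le4\,\frac{\cut_{\Gamma'}(\mathcal P)}{nD}+\frac{4\xi}{D}.
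$$
\end{lemma}
\begin{proof}
Keep each edge independently with probability $p=D/(2\Delta)$. If a fixed partition cuts $c$ edges, of which $c'$ are kept, then $\E e^{pc/2-c'}\le1$. A partition into connected parts is determined by a rooted spanning forest, so there are at most $(\Delta+1)^n$ of them. Hence $\xi_1=\max_{\mathcal P}(pc/2-c')\ge0$ satisfies $\E\xi_1\le n\ln(\Delta+1)$.

Now delete edges at nodes of degree above $D$ until there is no such node, and let $\xi_2$ be the number deleted. A sampled degree has mean and variance at most $D/2$. The inequality $(s-a)_+\le s^2/(4a)$ therefore gives $\E\xi_2\le n/4$. Take $\xi=(\xi_1+\xi_2)/n$.
\end{proof}

\subsection{Smoothing}
The next lemma produces local fluxes which spread out a given source. The norm $\|\cdot\|$ is Euclidean.

\begin{lemma}\label{lm:smooth}
Let $\Gamma$ have $n$ nodes and degree at most $D$. Let $s\ge2$, $0<\phi<1$ and $t=\lceil8\phi^{-2}\log(2s)\rceil$. At cost $n(Dst)^{O(1)}$ one can delete at most $2\phi Dn$ edges so that each remaining component $Y$ is of one of two types.
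\begin{itemize}
\item[(a)] $|Y|\le2st$, and $\|\mu-\nu\|_{\Gamma,*}\le2t\|\mu\|$ for every probability vector $\mu$ on $Y$, where $\nu$ is uniform on $Y$.
\item[(b)] For every probability vector $\mu$ on $Y$ there is a probability vector $\nu$ on $Y$ with $\max\nu\le1/s$ and $\|\mu-\nu\|_{\Gamma,*}\le2t\|\mu\|$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\Gamma'$ be the current graph, initially $\Gamma$. The matrix $P=I-\Gamma'/(2D)$ is symmetric, stochastic and positive semidefinite. Put $\gamma=1/(2st)$. To test a node $u$, compute $q_0=\mathbf 1_u$ and $q_{i+1}=(Pq_i-\gamma)_+$ for $i<t$. By induction,
$$
q_i\le P^i\mathbf 1_u\le q_i+i\gamma ,
$$
and $q_i$ is supported in $\{v:P^i(u,v)>\gamma\}$, a set of at most $2st$ nodes. We say that $u$ passes if $\max q_t\le1/(2s)$. In that case $P^t(u,v)\le1/s$ for all $v$.

If $u$ fails, then $\|q_t\|>1/(2s)$, so some $q=q_i$ with $i<t$ satisfies
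$$
q^TPq\ge\|Pq\|^2\ge\|q_{i+1}\|^2\ge(2s)^{-2/t}\|q\|^2 .
$$
This gives $\Gamma'(q)\le D\phi^2\|q\|^2/2$. By the Cauchy-Schwarz inequality, the sum of $|q_v^2-q_{v'}^2|$ over the edges $vv'$ is at most $D\phi\|q\|^2$. Hence some nonempty level set $S$ of $q$ has at most $\phi D|S|$ boundary edges. We delete these edges, set $S$ aside, and continue until all remaining nodes pass. At most $\phi Dn$ edges are deleted.

A test has to be repeated only when an edge incident with the support of one of its $q_i$ is deleted. By the symmetry of $P^i$, a given node lies in these supports for at most $(t+1)/\gamma$ stored tests. This proves the bound on the cost.

For a component of the remaining nodes take $\nu=P^t\mu$. Then $\mu-\nu=\sum_{i<t}\Gamma'P^i\mu/(2D)$. Each term is the divergence of the flux $B^TP^i\mu/(2D)$ on $\Gamma'$, whose norm is at most $\|\mu\|$. This is (b).

Finally consider the sets $S$, and put $\psi=\phi/\log(2st)$. The power method, started from every unit vector, and Cheeger's inequality give one of two outcomes in polynomial time (cf.~\cite{KVV}). Either the second Laplacian eigenvalue of the graph induced on $S$ is at least $\psi^2/8$, or we find $S'\subset S$ with $|S'|\le|S|/2$ that is joined to $S\setminus S'$ by at most $\psi D|S'|$ edges. In the second case we split $S$ and recurse. A node is on the smaller side at most $\log(2st)$ times, so at most $\phi Dn$ further edges are deleted. The final pieces satisfy (a), because $\sqrt8/\psi\le2t$.
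\end{proof}

\subsection{The multilevel decomposition}
Put $D_j=32^j$ and $k_j=2^{j^2}$.

\begin{theorem}\label{th:SD}
Let $j_0$ exceed a suitable absolute constant, and let $\Gamma$ have $n$ nodes and degree at most $D_{j_0}$. At cost $O_{j_0}(n)$ one can construct the following objects for $j\ge j_0$:
\begin{itemize}
\item graphs $\Gamma_j$ of degree at most $D_j$ on decreasing node sets $V_j$, with $\Gamma_{j_0}=\Gamma$;
\item maps $\pi_j$ from a subset of $V_j$ onto $V_{j+1}$, whose fibers have size in $[k_j,2k_j)$;
\item partitions $\mathcal P_j$ of $V_j$ into parts connected in $\Gamma_j$.
\end{itemize}
The graphs and maps respect the components of $\Gamma$. For every outcome of the random choices:
\begin{itemize}
\item[(i)] $\Gamma_{j+1}\preceq2^{12j}\Gamma_j$ and $\sum_u(x_u-x_{\pi_ju})^2\le2^{6j}k_j\Gamma_j(x)$;
\item[(ii)] each part of $\mathcal P_j$ with more than $2^{11j^2}$ nodes is mapped by $\pi_j$ into a single part of $\mathcal P_{j+1}$;
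\item[(iii)] $R_{\Gamma_j}(u,v)\le2^{20j}$ whenever $u$ and $v$ lie in the same part of $\mathcal P_j$.
\end{itemize}
Moreover $\E\cut_\Gamma(\mathcal P_{j_0})\le16^{-j_0}nD_{j_0}$.
\end{theorem}
\begin{proof}
Set $\phi_j=2^{-4j-5}$ and $s_j=2^{10j^2}$, and let $t_j$ be the corresponding number in Lemma~\ref{lm:smooth}. Then $2t_j\le2^{9j}$, since $j$ is large. If $V_j$ is not empty, we perform one V-cycle with post-smoothing.

\emph{Restriction.} Apply Lemma~\ref{lm:ball} without $o$, with $\vol=D_j$, $k=k_jD_j$ and $\beta=\phi_j$. All tree paths have at most $2^{5j}$ edges. Large trees have at least $k_j$ nodes, and small trees have fewer. List each large tree in preorder and cut the list into groups with sizes in $[k_j,2k_j)$. Let $\pi_ju$ be the first entry of the group of $u$, and let $V_{j+1}$ be the set of first entries. Moving the edges with both ends in large trees by $\pi_j$ gives a graph $\bar\Gamma$ on $V_{j+1}$ of degree at most $2k_jD_j$. Draw $\Gamma_{j+1}$ from $\bar\Gamma$ by Lemma~\ref{lm:sample} with $D=D_{j+1}$.

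\emph{Coarse problem.} Construct $\mathcal P_{j+1}$ recursively.

\emph{Prolongation and smoothing.} Partition $V_j$ into the small trees and the preimages of the parts of $\mathcal P_{j+1}$. Delete the edges between these classes, and apply Lemma~\ref{lm:smooth} with $s_j$ and $\phi_j$. Let $\mathcal P_j$ consist of the resulting components.

Level $j$ costs $2^{O(j^2)}|V_j|$, and $|V_j|\le n/N_j$, where
$$
N_j=\prod_{j_0\le i<j}k_i .
$$
Since $\log N_j$ is cubic in $j$, the total cost is $O_{j_0}(n)$.

By Lemma~\ref{lm:group}, each tree edge lies on at most $4k_j$ of the paths from $u$ to $\pi_ju$. It lies on at most $2D_{j+1}$ of the paths that start at ends of sampled edges. Applying the Cauchy-Schwarz inequality along the paths gives the second bound in (i), and also $\Gamma_{j+1}\preceq(3+6\cdot2^{5j}D_{j+1})\Gamma_j$, which is the first. A part of type (a) has at most $2s_jt_j\le2^{11j^2}$ nodes. A part of type (b) has at least $s_j>k_j$ nodes and so lies in the preimage of a part. This proves (ii).

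For (iii) we prove a stronger statement by downward induction.

\smallskip
\noindent{\bf Stable decomposition (SD)}: for each $Y\in\mathcal P_j$ there is a probability vector $c_Y$ on $V_j$ such that every probability vector $\mu$ on $Y$ satisfies
$$
\|\mu-c_Y\|_{\Gamma_j,*}\le2^{9j}\|\mu\|+2^{-4j^2}.
$$

For type (a) let $c_Y$ be uniform on $Y$. For type (b) let $Y'\in\mathcal P_{j+1}$ contain $\pi_jY$, and put $c_Y=c_{Y'}$. Take $\nu$ from Lemma~\ref{lm:smooth}, and let $\nu'$ be its image under $\pi_j$. Then $\|\nu\|\le2^{-5j^2}$ and $\|\nu'\|\le\sqrt{2k_j}\,\|\nu\|$. We split
$$
\mu-c_Y=(\mu-\nu)+(\nu-\nu')+(\nu'-c_{Y'}).
$$
The first term has dual norm at most $2^{9j}\|\mu\|$. By (i), \eqref{dual} and the induction hypothesis, the other two contribute at most
$$
2^{3j}\sqrt{k_j}\,2^{-5j^2}+2^{6j}\Big(2^{9j+9}\sqrt{2k_j}\,2^{-5j^2}+2^{-4(j+1)^2}\Big)\le2^{-4j^2}.
$$
This proves (SD). Applying it to $\mathbf 1_u$ and $\mathbf 1_v$ gives (iii).

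Finally let $\theta_j=\cut_{\Gamma_j}(\mathcal P_j)/(|V_j|D_j)$, with $\theta_j=0$ if $V_j$ is empty. Since $|V_{j+1}|\,2k_jD_j\le2|V_j|D_j$, Lemmas~\ref{lm:ball}, \ref{lm:sample} and \ref{lm:smooth} give
$$
\E\theta_j\le3\phi_j+8\,\E\theta_{j+1}+\frac{8\,(1+\ln(2k_jD_j+1))}{D_{j+1}} .
$$
Downward induction yields $\E\theta_j\le16^{-j}$.
\end{proof}

\begin{remark}\rm
Unrolling (SD) writes a unit flux from $u$ to $v$ as a sum of prolongated local fluxes whose norms are summable over the levels. The resistance bound does not deteriorate with the depth of the recursion, because a source has been spread out before it reaches a coarse level.
\end{remark}

\section{Coarsening of Implicit Edges}
From now on $j_0=\lceil\log\log K\rceil$ and $D=D_{j_0}$, so that $\log^5K\le D\le32\log^5K$.

A \emph{family} of size $n$ consists of three things:
\begin{itemize}
\item the output of Theorem~\ref{th:SD} for a graph $\Gamma$ with $n$ nodes;
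\item a weight $\omega>0$ that is constant on each component of $\Gamma$;
\item a set of weighted \emph{retired} edges, each of which joins two nodes in the same part of $\mathcal P_{j_0}$.
\end{itemize}
If $d_u$ is the number of retired edges at $u$, we require
\begin{equation}\label{omega}
d_uw_e\le\omega(u)\quad\text{for every retired edge $e$ at $u$.}
\end{equation}
A disjoint union of families is a family. We write $\omega\Gamma_j$ for $\Gamma_j$ with conductances $\omega$. The bounds (i) and (iii) apply to it component by component.

Starting from a part of $\mathcal P_{j_0}$, follow the parts given by (ii) until one is reached that has at most $2^{11j^2}$ nodes, where $j$ is its level. Up to and including that level, we call the original part and its retired edges \emph{active}. Let $H^{(j)}$ be the graph of the retired edges active on level $j$, with their ends moved to $V_j$ by $\pi_{j-1}\circ\dots\circ\pi_{j_0}$. The two ends of such an edge lie in the same part of $\mathcal P_j$.

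For an \emph{age} $a=0,1,2,\dots$, let $j(a)$ be the least $j\ge j_0$ with $N_j\ge K^a$. For large $K$,
\begin{equation}\label{slack}
2^{40j^2}\le K^{\delta(a+1)}\qquad\text{for } j_0\le j\le j(a+1).
\end{equation}
Indeed, if $j\le2j_0+2$, then $j^2\lesssim(\log\log K)^2$. Otherwise $j^3\lesssim\log N_{j-1}<(a+1)\log K$, and $j\ge j_0$ is large.

We define
$$
H_a=H^{(j(a))},\qquad S_a=\Lambda^a\sum_{j\ge j(a)}2^{-7j^2}\omega\Gamma_j,\qquad C_a=H_a+S_a .
$$
The graph $S_a$ is stored explicitly, whereas $H_a$ is never assembled. When the age increases, some edges of $S_a$ are released. Let $Q_a$ consist of $\lceil K^{\delta-a}N_j\rceil$ parallel copies of each edge of $S_a$ that belongs to a level $j$ with $j(a)\le j<j(a+1)$. Each copy has the conductance that the edge has in $S_a$.

\begin{lemma}\label{lm:age}
We have $S_0\preceq\omega\Gamma$, and for all $a\ge0$,
\begin{equation}\label{age}
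\tfrac13C_a\preceq C_{a+1}+Q_a\preceq6\Lambda C_a .
\end{equation}
The graphs $C_a$ and $Q_a$ are supported on $V_{j(a)}$, which has at most $nK^{-a}$ nodes. Both $|S_a|$ and $|Q_a|$ are at most $nK^{2\delta-(1-\delta)a}$.
\end{lemma}
\begin{proof}
By (i), $\omega\Gamma_j\preceq2^{6j^2}\omega\Gamma$, which gives the first claim.

Regard $\|x\|_{H^{(j)}}$ as the Euclidean norm of a vector indexed by all retired edges, with zero entries at the inactive ones. We estimate the change of this vector from level $j$ to level $j+1$. By \eqref{omega}, the retired edges moved to one node of $V_j$ have total conductance at most $2^jN_j\omega$. By (i), the edges that stay active contribute at most $2\cdot2^jN_j\,2^{6j}k_j\,\omega\Gamma_j(x)$ to the squared change.

Every other active edge has both ends in a connected part $Y$ with $|Y|\le2^{11j^2}$. The squared difference of $x$ across it is at most $|Y|$ times the energy of $\Gamma_j$ inside $Y$. These edges contribute at most $2^{22j^2}2^jN_j\,\omega\Gamma_j(x)$. The squared change is thus at most $2^{23j^2}N_j\,\omega\Gamma_j(x)$. Summing over the levels, with the Cauchy-Schwarz inequality and \eqref{slack}, we obtain
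$$
\big(\|x\|_{H_a}-\|x\|_{H_{a+1}}\big)^2\le\sum_{j(a)\le j<j(a+1)}2^{24j^2}N_j\,\omega\Gamma_j(x)\le Q_a(x).
$$
In this range $K^a\le N_j<K^{a+1}$. The number of copies of an edge is therefore between $1$ and $2K^{\delta-a}N_j\le2\Lambda$, and
$$
S_a\preceq S_{a+1}+Q_a\preceq2\Lambda S_a .
$$
The last two displays give \eqref{age}. The counts follow from $|\Gamma_j|\le nD_j/N_j$ and \eqref{slack}.
\end{proof}

We shall \emph{place} each node of $V_{j(a)}$ at a vertex of a larger graph, possibly several nodes at the same vertex. All inequalities between quadratic forms are preserved, since a vector on the vertices defines one on the nodes.

\begin{lemma}\label{lm:eval}
Let $A\succeq C_a$ and let $\tau>0$ be fixed. At cost $O_K(nK^{2\delta-(1-\delta)a})$ one can add to a given vector an unbiased estimate of $C_ax$ whose mean square error in $\|\cdot\|_{A,*}$ is at most $\tau^2H_a(x)$.
\end{lemma}
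\begin{proof}
We may assume $nK^{-a}\ge1$, since otherwise $C_a=0$. The product $S_ax$ is computed exactly. Put $j=j(a)$. Choose a node $u$ of $\Gamma$ uniformly, and then a retired edge $e$ at $u$ uniformly. If there is none, or if $e$ is inactive on level $j$, the sample is zero. Otherwise the sample is
$$
\tfrac12nd_uw_e\,(\chi\cdot x)\,\chi ,
$$
where $\chi$ is the incidence vector of the moved edge. Its mean is $H_ax$, and it costs $O(j)$ to follow the maps $\pi_i$.

Since $A\succeq S_a$, property (iii) gives $\|\chi\|_{A,*}^2\le2^{20j+7j^2}/(\Lambda^a\omega(u))$. By \eqref{omega} and \eqref{slack}, the second moment of a sample in $\|\cdot\|_{A,*}$ is at most
$$
n2^{8j^2}\Lambda^{-a}H_a(x)\le nK^{\delta-a}H_a(x).
$$
We average $\lceil\tau^{-2}nK^{\delta-a}\rceil$ independent samples, and use $j\le K^{\delta(a+1)}$ for the cost.
\end{proof}

\section{Application to Weighted Graphs}
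For a weighted graph $G$, let $\underline G$ be the subgraph that keeps only one heaviest edge between each pair of adjacent vertices. We shall replace most edges of $G$ by a family.

\begin{theorem}\label{th:reduce}
Let the edges of $G$ be sorted by the binary exponents of their conductances. At expected cost $O_K(|G|)$ one can find a forest $T$, a graph $X$, and a family of size $n'$ placed at vertices of $G$, such that always
\begin{equation}\label{reduce}
\tfrac12G\preceq\Lambda T+X+C_0\preceq4K^\delta\,(G+K\underline G),
\end{equation}
and $\E(n'+|X|)\le K^{\delta-1}|G|$.
\end{theorem}

The proof occupies the next two subsections, in which $m=|G|$. We use two published algorithms. A minimum spanning forest can be found in expected linear time~\cite{KKT}. A sequence of unions and finds can be performed in linear time if the unions follow the edges of a forest known in advance~\cite{GT}.

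\subsection{The forest}
Let $p=\lceil K^{\delta/8}\rceil$, $\beta=1/(2p)$ and $R=\lceil4\beta^{-1}\log K\rceil$. Let $z$ be the power of two in $[7R,14R)$, and put $y=2z$ and $\sigma=y(y/p)^{8/\delta}$. For large $K$ we have $\sigma z\le K^{\delta/2}$.

We grow a forest $F$ in rounds $i\in\mathbb Z$, following~\cite{AKPW}. Its trees are small or large, and initially they are small singletons. An edge becomes \emph{live} in the round $i$ for which $y^{i-1}<1/w_e\le y^i$. Rounds without live edges are skipped.

In round $i$, consider the graph of the live edges in which each small tree is contracted to a node and all large trees together are contracted to the node $o$. We ignore the small trees that contain no end of a live edge. The volume of a small tree is its number of vertices plus the number of ends of live edges in it. Apply Lemma~\ref{lm:ball} with $k=K$, and add the resulting edges to $F$ with \emph{rank} $i$. A new large tree receives as its \emph{root} a vertex of its root node. Old large trees keep their roots and are never merged in $F$.

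A live edge is \emph{settled} in round $i$ if its ends now lie in one small tree, or if both lie in large trees. Every other live edge is replaced by $p$ parallel copies, each with $1/p$ times its conductance, and these are live in round $i+1$. This splitting does not change the Laplacian.

At most a fraction $1/(2p)$ of the live edges is split. The numbers of live edges, summed over all rounds, are therefore at most $2m$. Small trees have fewer than $K$ vertices, so all rounds together cost $O_K(m)$. Each new large tree has volume at least $K$, and each vertex enters a large tree only once. Hence the set $Z$ of roots satisfies
$$
|Z|\le6m/K .
$$
The copies of an edge are settled in the same round. This happens at the latest when there are $K$ of them, that is, after at most $8/\delta$ splittings. Consequently
\begin{equation}\label{weights}
y^{-i}\le w_e\le\sigma y^{-i}\qquad\text{for every edge $e$ settled in round $i$.}
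\end{equation}

Give an edge of rank $i$ the \emph{length} $z^i$. After round $i$, small trees have diameter at most $z^{i+1}$, and vertices of large trees are within distance $z^{i+1}$ of their roots. This follows by induction, as the two quantities are at most $(4R+1)z^i$ and $(6R+1)z^i$.

Next regard each edge settled in large trees as an edge between the two roots, with its round as key and as rank. Let $F'$ be a minimum spanning forest for these keys. Then $T=F+F'$ is a forest, and $T\preceq\underline G$.

We cluster $Z$ along $F'$ in steps $i$, starting from singletons. In step $i$, the uncontracted edges of $F'$ with key at most $i$ form a forest on the current clusters. Let $n_i$ be the number of its non-isolated nodes. Partition these nodes into stars with at least two nodes each, and contract the stars. Steps with $n_i=0$ are skipped. Each step contracts at least $n_i/2$ edges, so
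\begin{equation}\label{ni}
\sum_in_i\le2|Z| .
\end{equation}
By~\cite{KKT,GT}, the expected cost is $O(m)$. An edge of $F'$ with key at most $i$ joins two roots at distance at most $3z^{i+1}$ in $T$. By induction, the clusters have diameter at most $12z^{i+1}$ after step $i$.

The \emph{cells} of round $i$ are subtrees of $T$ of two kinds. The first kind are the small trees after round $i$. For the second kind, take a cluster as it is before step $i$, and unite the large trees of its roots, as they are after round $i$, by its contracted edges. The cells of round $i$ are disjoint, consist of edges of rank at most $i$, and have diameter at most $4z^{i+1}$. By the minimality of $F'$, an edge settled in round $i$ either lies within one cell or joins two of the $n_i$ cells counted in step $i$.

For a path or an edge $P$, let $\Delta_Px$ be the difference of $x$ between its ends.

\begin{lemma}\label{lm:paths}
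For each $i$, let $\mathcal F_i$ be a collection of paths in cells of round $i$ which uses each edge at most $c$ times. Then
$$
\sum_i\sum_{P\in\mathcal F_i}y^{-i}(\Delta_Px)^2\le8cz\,T(x).
$$
\end{lemma}
\begin{proof}
An edge $g$ of rank $i(g)$ has $w_g\ge y^{-i(g)}$. For $P\in\mathcal F_i$, the Cauchy-Schwarz inequality gives
$$
y^{-i}(\Delta_Px)^2\le4z^{i+1}y^{-i}\sum_{g\in P}z^{-i(g)}(\Delta_gx)^2\le4z\sum_{g\in P}2^{i(g)-i}w_g(\Delta_gx)^2 .
$$
Sum over the paths and over $i\ge i(g)$.
\end{proof}

\subsection{The family}
Fix a preorder of $T$. For each round $i$ and each cell of that round, list the ends in this cell of the edges settled in round $i$. Order them by the preorder number of the end, breaking ties by the preorder number of the other end. One radix sort produces all lists.

For $t=0,1,\dots$, as long as $K_t=2^{-t}K>D$, we process the $\ell_t$ edges that remain; initially $\ell_0\le2m$. Cut each list of remaining ends into consecutive groups of size $K_t$, the last group being possibly smaller. Place each group at the vertex of its first entry. Edges with both ends in one group are removed. The others form a graph of degree at most $K_t$ on the groups they meet. Let $n'_t$ be its number of nodes.

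Sample this graph by Lemma~\ref{lm:sample} with degree $D$, and apply Theorem~\ref{th:SD} to the sample. Edges of the unsampled graph that join two nodes of one part are retired, and the others remain. A group from round $i$ gets the weight
$$
\omega=\sigma K_ty^{-i},
$$
so \eqref{omega} follows from \eqref{weights}. Our family is the disjoint union of these families over $t$. The graph $X$ consists of the edges that remain at the end, in their original positions.

\begin{proof}[Proof of Theorem~\ref{th:reduce}]
A cell whose list is a single group gives a node only if it is joined to another cell. By \eqref{ni},
$$
n'_t\le2|Z|+4\ell_t/K_t\le12m/K+4\ell_t/K_t .
$$
Lemma~\ref{lm:sample} and Theorem~\ref{th:SD} bound the conditional expectation of $\ell_{t+1}$ by
$$
n'_tK_t\Big(4\cdot16^{-j_0}+\frac{4(1+\ln(K+1))}{D}\Big)\le\frac{n'_tK_t}{100}.
$$
By induction, $\E\ell_t\le2^{1-t}m$ and $\E n'_t\le20m/K$. Hence $\E n'\le20m(\log K)/K$ and $\E|X|\le2mD/K$. This proves the bound on the size, and the bound on the cost follows.

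The graph $H_0$ arises from $G-X$ by moving each end to the first entry of its group; the removed edges become loops. In pass $t$, Lemma~\ref{lm:group} shows that the paths of these moves use each edge of a cell at most $2K_t$ times. By \eqref{weights} and Lemma~\ref{lm:paths},
$$
\big(\|x\|_{G-X}-\|x\|_{H_0}\big)^2\le2\sigma\sum_t16K_tz\,T(x)\le\Lambda T(x).
$$
Thus
\begin{equation}\label{H0}
G\preceq X+2H_0+2\Lambda T,\qquad H_0\preceq2G+2\Lambda T .
\end{equation}

It remains to bound $S_0\preceq\omega\Gamma$. Let $G'$ consist of the sampled edges of all passes, in their original positions and with conductances $\omega$. In each pass, their ends give paths that use each edge of a cell at most $2D$ times. Lemma~\ref{lm:paths} therefore gives
$$
\omega\Gamma\preceq3G'+96\,\sigma zDK\,T .
$$
Fix two vertices $u,v$, and let $c_i$ be the number of edges between them that are settled in round $i$. Their remaining ends at $u$ are consecutive in their list, so they meet at most $c_i/K_t+2$ groups in pass $t$. Each group meets at most $D$ sampled edges. The conductance of $G'$ between $u$ and $v$ is thus at most
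$$
\sigma D\log K\sum_{i:\,c_i>0}(c_i+2K)\,y^{-i}.
$$
By \eqref{weights}, $\sum_ic_iy^{-i}$ is at most the conductance of $G$ between $u$ and $v$, and $\sum_{i:\,c_i>0}y^{-i}$ is at most twice that of $\underline G$. Since $\sigma z\le K^{\delta/2}$ and $T\preceq\underline G$, we conclude that $S_0\preceq K^\delta(G+K\underline G)$ for large $K$. Together with \eqref{H0} and $X\preceq G$, this proves \eqref{reduce}.
\end{proof}

\subsection{The hierarchy}
One family is created on each level. We mark the family of level $f$, whose size is $n_f$, by an additional index. The operator on level $h$ has the form
\begin{equation}\label{Ah}
A_h=E_h+\sum_{f<h}C_{f,h-f-1},
\end{equation}
where $E_h$ is an explicit graph and $E_0=L$. If $A_h$ has more than one vertex, we apply Theorem~\ref{th:reduce} to
$$
G_h=E_h+\sum_{f<h}Q_{f,h-f-1}.
$$
This gives $T_h$, $X_h$ and the family of level $h$. We set
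$$
M_h=\Lambda T_h+X_h+\sum_{f\le h}C_{f,h-f}.
$$
Call a vertex \emph{terminal} if it is an end of an edge of $X_h$, or if it carries a node of $V_{f,j(h-f)}$ for some $f\le h$. If there is no such vertex, declare an arbitrary one terminal. All other vertices meet only the forest $\Lambda T_h$. We eliminate them repeatedly as long as one has degree at most two. The resulting Schur complement is $A_{h+1}$. It has the form \eqref{Ah}, with $E_{h+1}$ the union of $X_h$ and the reduced forest.

\begin{theorem}\label{th:hier}
A hierarchy with (SE), (RE) and (GC) can be constructed at expected cost $O_K(m)$.
\end{theorem}
\begin{proof}
\emph{(SE).} Let $A_h'=G_h+\sum_{f<h}C_{f,h-f}$. By \eqref{age}, $\frac13A_h\preceq A_h'\preceq6\Lambda A_h$. The graph $\underline{G_h}$ contains at most one copy of each released edge, and that copy is an edge of some $S_{f,h-f-1}$. Hence $\underline{G_h}\preceq A_h$. Now \eqref{reduce} gives
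$$
\tfrac16A_h\preceq\tfrac12A_h'\preceq M_h\preceq4K^\delta(A_h'+KA_h)\preceq28K^{1+2\delta}A_h .
$$
In particular $M_h$ and $A_{h+1}$ are connected. Every tree of $T_h$ thus contains a terminal, and $A_{h+1}$ has at most twice as many vertices as there are terminals.

Define
$$
m_h=|E_h|+\sum_{f<h}n_fK^{2\delta-(1-\delta)(h-f-1)},
$$
and put $m_h=0$ from the last level on. On every other level, Lemma~\ref{lm:age} shows that $|G_h|\le m_h$ and that the number of vertices is $\lesssim m_h$. The elimination therefore costs $O_K(m_h)$.

\emph{(RE).} We apply $E_h$ exactly and use Lemma~\ref{lm:eval}, independently, for the families that are not yet empty. The errors have mean zero, so their mean squares add up to at most $\tau^2\sum_{f<h}H_{f,h-f-1}(x)\le\tau^2A_h(x)$. The cost is $O_K(m_h)$.

\emph{(GC).} Counting the terminals, we obtain
$$
m_{h+1}\lesssim|X_h|+\sum_{a=0}^hn_{h-a}K^{2\delta-(1-\delta)a}.
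$$
By Theorem~\ref{th:reduce},
$$
\E m_{h+1}\lesssim\sum_{a=0}^hK^{3\delta-1-(1-\delta)a}\,\E m_{h-a}.
$$
If $\E m_f\le mK^{-(1-4\delta)f}$ for all $f\le h$, the right-hand side is $\lesssim K^{-\delta}mK^{-(1-4\delta)(h+1)}$. For large $K$ this closes the induction, so
$$
\E m_h\le mK^{-0.96h},\qquad \E\sum_hK^{0.6h}m_h\le2m .
$$
We abandon the construction and start again as soon as a partial sum exceeds $4m$. Each attempt succeeds with probability at least $1/2$, and a successful attempt satisfies (GC).

Within an attempt there are $O(\log m)$ levels, and each level changes the range of the conductances by a factor of at most $m^{O(1)}$. The binary exponents therefore stay bounded by $m^{O(1)}$. Radix sort orders them on level $h$ at cost $O(m_h+\sqrt m)$. All other work on that level has expected cost $O_K(m_h)$. The total is $O_K(m)$.
\end{proof}

Since $K$ is an absolute constant, Theorems~\ref{th:conv} and \ref{th:hier} prove Theorem~\ref{th:main}.

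\begin{remark}\rm
The spectral bounds hold for every outcome of the set-up; its randomness affects only the cost. By Markov's inequality, relative error $\epsilon$ is attained with probability at least $1-\zeta$ at cost $O(m\log(1/(\epsilon\zeta)))$. The standard linear time reduction~\cite{Gr} extends the result to symmetric diagonally dominant matrices, provided the weights of the resulting graph satisfy our assumption on the exponents.
\end{remark}

\section{Conclusion and Future Work}
We have shown that graph Laplacian systems can be solved to fixed relative accuracy in expected linear time. A stable multilevel decomposition of fluxes bounds effective resistances independently of the size of the graph, and these bounds allow the coarse operators to be applied by sampling.

The result is asymptotic. Our choice of $K$ makes the constants far too large for computation, and we have not analyzed rounding errors. The flux we return satisfies the constraint in \eqref{flow} only up to the accuracy $\epsilon$, and we do not know how to make it exactly feasible at the same cost. It also remains open whether linear cost can be reached by a deterministic algorithm.

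\end{document}
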